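\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{microtype}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Area}{\operatorname{Area}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\disc}{\mathbb D}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The sharp isodiametric inequality]{The sharp isodiametric inequality for convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove Alexandrov's conjecture: the area $A$ and the intrinsic diameter $D$ of a closed convex surface satisfy $A/D^2\leq\pi/2$, with equality only for the doubly covered disc. The proof is a two-point maximum principle comparing the distance function with the Green function. It also gives the sharp area--diameter inequality for two-spheres with any lower curvature bound.
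\end{abstract}

\maketitle

\section{Introduction}

By a \emph{closed convex surface} we mean either the boundary of a convex body in $\mathbb R^3$ or the double of a compact convex plane domain, always with the intrinsic metric. We write $A$ for its area and $D$ for its diameter. The doubly covered disc has $A/D^2=\pi/2$, and Alexandrov~\cite[p.~417]{Alexandrov} conjectured that every other closed convex surface has a smaller ratio. The bound $\pi/2$ has been verified for tetrahedra, rectangular boxes, surfaces of revolution and ellipsoids; see~\cite{FreitasKrejcirik,Zalgaller} and the references there.

For general surfaces, Bishop's inequality yields the constant $\pi$. After work of Sakai~\cite{Sakai} and Shioya~\cite{Shioya93}, the constant was lowered to $8/\pi\approx2.546$ by Calabi and Cao~\cite{CalabiCao} and to about $2.486$ by Shioya~\cite{Shioya}. The best bound we know of is $2\pi/3\approx2.094$, due to Stehl\'{\i}k~\cite{Stehlik}. We prove the conjecture, including the case of equality.

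\begin{theorem}\label{thm:main}
  The area $A$ and intrinsic diameter $D$ of a closed convex surface satisfy
  \begin{equation}\label{eq:main}
    \frac{A}{D^2}\leq\frac{\pi}{2}.
  \end{equation}
  Equality holds if and only if the surface is isometric to a doubly covered disc.
\end{theorem}

The main idea is already visible in the smooth case, whose proof is short.

\begin{theorem}\label{thm:smooth}
  Every smooth Riemannian two-sphere of nonnegative Gaussian curvature satisfies~\eqref{eq:main}.
\end{theorem}

By Alexandrov's realization theorem~\cite{Alexandrov}, such a sphere is isometric to a closed convex surface, so Theorem~\ref{thm:main} shows that the inequality in Theorem~\ref{thm:smooth} is always strict.

In Section~\ref{sec:proof} we prove Theorem~\ref{thm:smooth} and extend the argument to all closed convex surfaces. The case of equality takes longer and occupies Section~\ref{sec:equality}. Section~\ref{sec:relation} compares the proof with earlier ones and credits the techniques it borrows. In Section~\ref{sec:kappa} we obtain the sharp inequality under an arbitrary lower curvature bound.

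\section{The proof}\label{sec:proof}

Let $g_0$ be the round metric on the unit sphere $S^2\subset\mathbb R^3$, with Laplacian $\Delta_0$ and area measure $dA_0$, and let $|x-y|$ be the chordal distance. Our Laplacians are traces of Hessians. A \emph{stereographic coordinate} is a holomorphic coordinate $\zeta$ on $S^2$ minus a point, its pole, given by stereographic projection.

Let $M$ be as in Theorem~\ref{thm:smooth}, with distance $d$, curvature $K$ and Laplacian $\Delta$. By uniformization, $M=(S^2,e^{2\lambda}g_0)$ with $\lambda$ smooth. Choose a solution $\psi$ of
\begin{equation}\label{eq:psi}
  \Delta_0\psi=\frac12-\frac{2\pi}{A}e^{2\lambda},
\end{equation}
which exists because the right-hand side has integral zero. For $x\neq y$ put
\begin{equation}\label{eq:G}
  G(x,y)=\log|x-y|+\psi(x)+\psi(y).
\end{equation}
Up to normalization, this is the Green function of $M$. In a stereographic coordinate $\zeta$ it takes the form
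\begin{equation}\label{eq:U}
  G(x,y)=\log|\zeta(x)-\zeta(y)|-U(x)-U(y),\qquad \Delta U=\frac{2\pi}{A},
\end{equation}
where $U=\frac12\log\frac{1+|\zeta|^2}{2}-\psi$; here we used $\Delta_0\log(1+|\zeta|^2)=1$. For a function $h$ of one variable we write
\[
  \cL h(t)=4\Bigl(h''(t)+\frac{h'(t)}t\Bigr),
  \qquad\text{so that}\qquad\cL(\log t)=0,\quad\cL(t^2)=16.
\]

\begin{lemma}\label{lem:smooth}
  Let $x_0\neq y_0$ be points of $M$ other than the pole of $\zeta$, and let $\ell=d(x_0,y_0)$. Let $h$, $\varphi_1$, $\varphi_2$ be $C^2$ near $\ell$, $x_0$, $y_0$ respectively, with $h'(\ell)>0$. If
  \begin{equation}\label{eq:twopoint}
    h\bigl(d(x,y)\bigr)-\log|\zeta(x)-\zeta(y)|+\varphi_1(x)+\varphi_2(y)
  \end{equation}
  has a local minimum at $(x_0,y_0)$, then
  \[
    \cL h(\ell)+\Delta\varphi_1(x_0)+\Delta\varphi_2(y_0)\geq0.
  \]
\end{lemma}

\begin{proof}
  Let $\gamma\colon[0,\ell]\to M$ be a shortest path from $x_0$ to $y_0$, and let $e_1=\gamma'$, $e_2$ be a positively oriented parallel orthonormal frame along it. We move the two endpoints in opposite directions: for $j=1,2$ let
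  \[
    x_j(\tau)=\exp_{x_0}\bigl(\tau e_j(0)\bigr),\qquad
    y_j(\tau)=\exp_{y_0}\bigl(-\tau e_j(\ell)\bigr).
  \]
  Put $\ell_1(\tau)=\ell-2\tau$, and let $\ell_2(\tau)$ be the length of the curve $s\mapsto\exp_{\gamma(s)}\bigl(\tau(1-2s/\ell)e_2(s)\bigr)$. For small $|\tau|$ we have $d(x_j(\tau),y_j(\tau))\leq\ell_j(\tau)$, with equality at $\tau=0$. The first and second variation formulas give $\ell_2'(0)=0$ and
  \begin{equation}\label{eq:second}
    \ell_2''(0)=\int_0^\ell\Bigl(\frac4{\ell^2}-K(\gamma(s))\Bigl(1-\frac{2s}\ell\Bigr)^2\Bigr)ds\leq\frac4\ell.
  \end{equation}
  Evaluate \eqref{eq:twopoint} at $(x_j(\tau),y_j(\tau))$ and replace the distance by $\ell_j(\tau)$. Since $h$ is increasing near $\ell$, the result is a $C^2$ function of $\tau$ with a local minimum at $0$. The sum over $j=1,2$ of the second derivatives at $0$ is therefore nonnegative.

  To this sum, $h$ contributes $4h''(\ell)+h'(\ell)\ell_2''(0)\leq\cL h(\ell)$, and $\varphi_1,\varphi_2$ contribute their Laplacians. The logarithm contributes nothing. Indeed, it is harmonic in each variable, so only its mixed derivatives remain. For the $j$th variation these give
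  \[
    2\Re\frac{a_jb_j}{(\zeta(x_0)-\zeta(y_0))^2},\qquad
    a_j=d\zeta\bigl(x_j'(0)\bigr),\quad b_j=d\zeta\bigl(y_j'(0)\bigr).
  \]
  As $\zeta$ is holomorphic, $a_2=ia_1$ and $b_2=ib_1$, so the two terms cancel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
  Fix $0<\varepsilon<1$ and $R>D$, and let
  \[
    h(t)=(1-\varepsilon)\Bigl(\log t-\frac{t^2}{2R^2}\Bigr).
  \]
  Then $h'>0$ on $(0,D]$ and $\cL h=-8(1-\varepsilon)/R^2$. Since $d(x,y)/|x-y|$ is bounded below by a positive constant and $\psi$ is bounded,
  \[
    h\bigl(d(x,y)\bigr)-G(x,y)\geq-\varepsilon\log|x-y|-C
  \]
  for some constant $C$. The left-hand side thus tends to $+\infty$ at the diagonal, and attains its minimum at a pair of distinct points. By \eqref{eq:U}, Lemma~\ref{lem:smooth} applies there with $\varphi_1=\varphi_2=U$, and gives
  \[
    -\frac{8(1-\varepsilon)}{R^2}+\frac{4\pi}A\geq0.
  \]
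  Letting $\varepsilon\downarrow0$ and $R\downarrow D$, we obtain $A\leq\pi D^2/2$.
\end{proof}

From here to the end of Section~\ref{sec:equality}, $M$ is an arbitrary closed convex surface. To treat the case of equality we need a version of Lemma~\ref{lem:smooth} on $M$ itself. In place of uniformization we use the theorem of Reshetnyak and Huber; see~\cite[Chapter~7]{Reshetnyak} and~\cite[Theorem~7.3 and Proposition~7.5]{Troyanov}. Recall that the curvature measure $\omega$ of $M$ is nonnegative, has total mass $4\pi$, and gives mass less than $2\pi$ to each point. The theorem says that $M$ can be identified homeomorphically with $S^2$ in such a way that, for some constant $c$ and
\[
  \lambda(x)=c-\frac1{2\pi}\int_{S^2}\log|x-y|\,d\omega(y),
\]
the distance $d(x,y)$ is the infimum of $\int_\gamma e^\lambda\,ds_0$ over rectifiable curves $\gamma$ from $x$ to $y$, and the area measure is $dA=e^{2\lambda}dA_0$. Thus $\Delta_0\lambda=1-\omega$, and the metric is smooth and flat outside the support $\Sigma$ of $\omega$.

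The function $\lambda$ is bounded below. Every point lies in an open disc of $\omega$-mass less than $2\pi$, so Jensen's inequality shows that $e^{2\lambda}\in L^p$ for some $p>1$. Hence \eqref{eq:psi} has a continuous solution, and we define $G$ and $U$ as before. For a continuous function $\varphi$ and a constant $b$, we write $\Delta\varphi\leq b$ if $\Delta_0\varphi\leq be^{2\lambda}$ in the sense of distributions, and similarly for $\geq$ and $=$. With this convention \eqref{eq:U} remains valid.

We approximate $M$ within its conformal class. Let $P_t$ be the heat semigroup of $g_0$, and put $\lambda_n=P_{1/n}\lambda-1/n$. Since $\Delta_0\lambda\leq1$, the smooth functions $\lambda_n$ increase pointwise to $\lambda$. The metrics $g_n=e^{2\lambda_n}g_0$ have curvature $e^{-2\lambda_n}P_{1/n}\omega\geq0$, and $e^{2\lambda_n}\to e^{2\lambda}$ in $L^p$.

Their distance functions $d_n$ increase uniformly to $d$. To see this, fix $x$ and $y$. By the Arzel\`a--Ascoli theorem, a subsequence of $g_n$-shortest paths from $x$ to $y$ converges to a curve whose $g_k$-length is at most $\lim_nd_n(x,y)$ for every $k$. Monotone convergence gives $d(x,y)\leq\lim_nd_n(x,y)$, and Dini's theorem makes the convergence uniform.

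Let $m\in M$ and $\rho=d(m,\cdot)$, and let $B(m,r)=\{\rho<r\}$. Passing to the limit in the Laplacian comparison theorem, in the identity $|\nabla_0d_n(m,\cdot)|=e^{\lambda_n}$ and in Bishop's inequality, we find that $\rho\in W^{1,2}(S^2)$ and
\begin{gather}
  \Delta\rho^2\leq4,\qquad\Delta\log\rho\leq0\ \text{ on }M\setminus\{m\},\qquad
  |\nabla_0\rho|\leq e^\lambda\ \text{ a.e.},\label{eq:comparison}\\
  \Area(B(m,r))\leq\pi r^2.\label{eq:bishop}
\end{gather}

\begin{lemma}\label{lem:convex}
  Let $x_0\neq y_0$ and $\ell=d(x_0,y_0)$. Let $h$ be $C^2$ near $\ell$ with $h'(\ell)>0$, and let $\varphi_1$, $\varphi_2$ be continuous near $x_0$, $y_0$ respectively, with $\Delta\varphi_j\leq b_j$. If
  \[
    h\bigl(d(x,y)\bigr)-G(x,y)+\varphi_1(x)+\varphi_2(y)
  \]
  has a local minimum at $(x_0,y_0)$, then
  \[
    \cL h(\ell)+\frac{4\pi}A+b_1+b_2\geq0.
  \]
\end{lemma}

\begin{proof}
  Adding $\delta\,d(x,x_0)^2+\delta\,d(y,y_0)^2$ makes the minimum strict, and by \eqref{eq:comparison} costs only $4\delta$ in each $b_j$. As $\delta>0$ is arbitrary, we may assume that the minimum is strict.

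  Choose $\zeta$ with pole different from $x_0$ and $y_0$, and a coordinate disc containing both points. Let $V$ and $V_n$ be the logarithmic potentials of the area measures of $M$ and of $g_n$ restricted to this disc, normalized so that $\Delta V=1$ and $\Delta_{g_n}V_n=1$ in the disc. The $V_n$ are smooth there, and converge uniformly to $V$ because the densities converge in $L^p$.

  Put $c_j=b_j+2\pi/A$. The function $\varphi_j+U-c_jV$ is continuous and superharmonic, so by mollification it is a locally uniform limit of smooth superharmonic functions $s_{j,n}$. Then $\varphi_{j,n}=s_{j,n}+c_jV_n$ converges locally uniformly to $\varphi_j+U$, and $\Delta_{g_n}\varphi_{j,n}\leq c_j$. For large $n$, the function \eqref{eq:twopoint} formed with $d_n$ and the $\varphi_{j,n}$ has a local minimum at a pair $(x_n,y_n)$, and these pairs can be chosen to converge to $(x_0,y_0)$. Lemma~\ref{lem:smooth} gives $\cL h(d_n(x_n,y_n))+c_1+c_2\geq0$, and we let $n\to\infty$.
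\end{proof}

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:main}]
  Since $\lambda$ is bounded below and $\psi$ is continuous, the proof of Theorem~\ref{thm:smooth} applies word for word, with Lemma~\ref{lem:convex} (for $\varphi_1=\varphi_2=0$) in place of Lemma~\ref{lem:smooth}.
\end{proof}

\section{The case of equality}\label{sec:equality}

The doubly covered unit disc has area $2\pi$ and diameter $2$: its two centres are at distance $2$, and any two of its points lie on a doubled chord, which is a closed curve of length at most $4$.

Conversely, suppose that equality holds in \eqref{eq:main}, and rescale so that $D=2$ and $A=2\pi$. Then $\Delta U=1$. For $x\neq y$ define
\[
  u(x,y)=F\bigl(d(x,y)\bigr)-G(x,y),\qquad F(t)=\log t-\frac{t^2}8.
\]
Note that $F'>0$ on $(0,2)$, that $F'(2)=0$, and that
\begin{equation}\label{eq:balance}
  \cL F+\frac{4\pi}A=0.
\end{equation}
The function $u$ is bounded below, and after adding a constant to $\psi$ we may assume that $\inf u=0$. Let
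\[
  Z=\{(x,y):x\neq y,\ u(x,y)=0\}.
\]
We shall show that $Z$ consists of the pairs of opposite points in two flat unit discs, and that these discs fill $M$.

\begin{lemma}\label{lem:test}
  \textup{(a)} There is a pair $(x,y)\in Z$ with $d(x,y)<2$.

  \textup{(b)} Let $(x_0,y_0)\in Z$ and $\ell=d(x_0,y_0)$. Let $k$ be $C^2$ near $\ell$ with $k'(\ell)>0$, and let $\varphi_j$, $b_j$ be as in Lemma~\ref{lem:convex}. If the restriction to $Z$ of
  \[
    \chi(x,y)=k\bigl(d(x,y)\bigr)+\varphi_1(x)+\varphi_2(y)
  \]
  has a local minimum at $(x_0,y_0)$, then $\cL k(\ell)+b_1+b_2\geq0$.
\end{lemma}

\begin{proof}
  (a) Choose a smooth function $\sigma$ on $\mathbb R$ with $\sigma(0)=-1$, with $\sigma'<0$ on $[0,\frac12]\cup[\frac32,2]$, and with $\sigma>0$ on $[\frac32,2]$. Let $k$ be a primitive of $\sigma(t)/t$ on $(0,\infty)$. Then $k(t)\to+\infty$ as $t\downarrow0$, and $\cL k=4\sigma'(t)/t$. For small $s>0$ the function $F+sk$ has positive derivative on $(0,2]$, and $u+sk(d)$ attains its minimum at a pair of distinct points. By Lemma~\ref{lem:convex} and \eqref{eq:balance}, $\sigma'(d)\geq0$ at this pair, so its distance lies in $[\frac12,\frac32]$. Any limit of these pairs as $s\downarrow0$ minimizes $u$, and so belongs to $Z$.

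  (b) As in the proof of Lemma~\ref{lem:convex}, we may assume that the minimum is strict. On a small compact neighbourhood of $(x_0,y_0)$, the minimum points of $u+s\chi$ then converge to $(x_0,y_0)$ as $s\downarrow0$. At these points Lemma~\ref{lem:convex} applies with $h=F+sk$, because $F'\geq0$ on $(0,2]$. By \eqref{eq:balance} it gives $s\bigl(\cL k(d)+b_1+b_2\bigr)\geq0$. Divide by $s$ and let $s\downarrow0$.
\end{proof}

Call $m\in M$ a \emph{centre} if there is a pair $(x,y)\in Z$ with $d(x,y)<2$ and $d(x,m)=d(y,m)=d(x,y)/2$. By Lemma~\ref{lem:test}(a), the set $\cC$ of centres is not empty. Write $B_m=B(m,1)$, and let $\disc\subset\mathbb C$ be the open unit disc.

\begin{lemma}\label{lem:flat}
  Let $m\in\cC$. Then $B_m\cap\Sigma=\emptyset$, and there is a $1$-Lipschitz embedding $f_m\colon\overline\disc\to M$ with $f_m(0)=m$ which restricts to an orientation-preserving local isometry of $\disc$ onto $B_m$. For $0<|z|\leq1$,
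  \begin{equation}\label{eq:opposite}
    \bigl(f_m(z),f_m(-z)\bigr)\in Z\qquad\text{and}\qquad d\bigl(f_m(z),f_m(-z)\bigr)=2|z|.
  \end{equation}
\end{lemma}

\begin{proof}
  Let $\rho=d(m,\cdot)$ and
  \[
    E(x,y)=\rho(x)^2+\rho(y)^2-\tfrac12d(x,y)^2
    =\tfrac12\bigl(\rho(x)-\rho(y)\bigr)^2+\tfrac12\Bigl(\bigl(\rho(x)+\rho(y)\bigr)^2-d(x,y)^2\Bigr).
  \]
  Then $E\geq0$, with equality exactly when $m$ is a midpoint of $x$ and $y$. Let $X$ be the set of $x\in B_m\setminus\{m\}$ for which some $y$ satisfies $u(x,y)=E(x,y)=0$. It is nonempty and closed in $B_m\setminus\{m\}$. We claim that it is open, and that $\Delta\rho^2=4$ on it.

  Let $x_1\in X$. Choose $\varepsilon>0$ so small that $h(t)=F(t)-\varepsilon t^2/2$ has positive derivative at $2\rho(x_1)$, and put
  \[
    v(x)=\inf_{y\neq x}\bigl(u(x,y)+\varepsilon E(x,y)\bigr)\geq0.
  \]
  Since $v(x_1)=0$, the value $v(x)$ is small for $x$ near $x_1$. Only points $y$ with $E(x,y)$ small then compete in the infimum, and for these $d(x,y)$ is close to $2\rho(x_1)$. So on a neighbourhood $N$ of $x_1$ the function $v$ is continuous, and the infimum is attained at points $y$ with $h'(d(x,y))>0$. Choose the pole of $\zeta$ outside $N$.

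  The function $v-\varepsilon\rho^2+4\varepsilon U$ is superharmonic on $N$. Otherwise there would be a disc in $N$, a harmonic function $\phi$ on it and a number $\delta>0$ such that $v-\varepsilon\rho^2+(4\varepsilon-\delta)U-\phi$ has a local minimum at a point $x_2$ of the disc. If $y_2$ attains the infimum defining $v(x_2)$, then
  \[
    h\bigl(d(x,y)\bigr)-G(x,y)+\bigl((4\varepsilon-\delta)U(x)-\phi(x)\bigr)+\varepsilon\rho(y)^2
  \]
  has a local minimum at $(x_2,y_2)$. Lemma~\ref{lem:convex}, with \eqref{eq:comparison} and \eqref{eq:balance}, would give $-8\varepsilon+(4\varepsilon-\delta)+4\varepsilon\geq0$, which is false.

  Thus $\Delta(v-\varepsilon\rho^2)\leq-4\varepsilon$ on $N$, and \eqref{eq:comparison} shows that $v$ is superharmonic. As $v\geq0$ and $v(x_1)=0$, it vanishes near $x_1$. This shows both that $x_1$ is an interior point of $X$ and that $\Delta\rho^2\geq4$ near $x_1$, which proves the claim. By connectedness, $X=B_m\setminus\{m\}$.

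  On this set $\rho^2\in W^{2,p}_{\mathrm{loc}}$, and the chain rule gives
  \[
    \Delta_0\log\rho=\frac2{\rho^2}\bigl(e^{2\lambda}-|\nabla_0\rho|^2\bigr).
  \]
  By \eqref{eq:comparison}, the left-hand side is nonpositive and the right-hand side is nonnegative. So $\log\rho$ is harmonic, and $|\nabla_0\rho|=e^\lambda$ almost everywhere. Locally $\rho=|z|$ for a holomorphic function $z$, and the conformal factor of the metric in the coordinate $\zeta$ is $|dz/d\zeta|$ almost everywhere. Its logarithm is then subharmonic as well as superharmonic, so $\omega$ vanishes on $B_m\setminus\{m\}$. A shortest path on a convex surface does not pass through a conical point~\cite{Alexandrov}, so $\omega(\{m\})=0$ as well. Hence $B_m$ is smooth and flat.

  The exponential map at $m$ now defines a local isometry $f_m$ of $\disc$ onto $B_m$. As $\rho$ is smooth on $B_m\setminus\{m\}$, the geodesics issuing from $m$ are the integral curves of $\nabla\rho$. Therefore $\rho(f_m(z))=|z|$ and $f_m$ is injective on $\disc$. For $0<|z|<1$ we have $f_m(z)\in X$, which gives \eqref{eq:opposite}. By continuity, $f_m$ and \eqref{eq:opposite} extend to $|z|=1$. Finally, if $f_m(z)=f_m(z')$ with $|z|=|z'|=1$, then $2=d(f_m(z'),f_m(-z))\leq|z+z'|$, so $z=z'$.
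\end{proof}

In particular, $B_m$ has area $\pi$ and is bounded by the Jordan curve $\partial B_m=f_m(\partial\disc)$.

\begin{lemma}\label{lem:finite}
  The set $\cC$ is finite.
\end{lemma}

\begin{proof}
  Every centre is the midpoint of a pair in $Z$ at distance $1$, so $\cC$ is compact. Suppose that $m\in\cC$ is not isolated. Choose $\zeta$ with pole outside $\overline{B_m}$, and put $f=\zeta\circ f_m$, an injective holomorphic function on $\disc$. Since $\Delta U=1$, we have $U(f_m(z))=|z|^2/4-\Re a(z)$ with $a$ holomorphic. By \eqref{eq:U}, for distinct $z,w\in\disc$,
  \begin{equation}\label{eq:utilde}
    F(|z-w|)-G\bigl(f_m(z),f_m(w)\bigr)=\frac{|z+w|^2}8-\Re H(z,w),
  \end{equation}
  where
  \[
    H(z,w)=\log\frac{f(z)-f(w)}{z-w}+a(z)+a(w)
  \]
  is holomorphic on $\disc\times\disc$. Take $z=c+t$ and $w=c-t$ with $c\in\disc$ and $t\neq0$ small. Then \eqref{eq:utilde} is the value of $u$ at a pair with midpoint $f_m(c)$. By Lemma~\ref{lem:flat}, it vanishes for all small $t$ exactly when $f_m(c)\in\cC$.

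  Thus $H(c+t,c-t)$ is independent of $t$ for a set of values $c$ accumulating at $0$. By the identity theorem, $H(z,w)=\eta(z+w)$ for a holomorphic function $\eta$. So \eqref{eq:utilde} equals $W(\frac{z+w}2)$, where
  \[
    W(c)=\tfrac12|c|^2-\Re\eta(2c)\geq0,
  \]
  and the zeros of $W$ in $\disc$ are the points $c$ with $f_m(c)\in\cC$.

  We now determine $f$. Put $q=\eta''$, $s=z+w$ and $t=z-w$. Applying $\partial_z\partial_w$ to $H$ gives
  \begin{equation}\label{eq:kernel}
    Q:=\frac{f'(z)f'(w)}{(f(z)-f(w))^2}=\frac1{t^2}+q(s).
  \end{equation}
  The first expression shows that $\partial_z\partial_w\log Q=-2Q$. Since $\partial_z\partial_w=\partial_s^2-\partial_t^2$, this reads $(\partial_s^2-\partial_t^2)\log(1+t^2q)=-2q$. Multiplying by $(1+t^2q)^2$, we get
  \[
    t^2\bigl(q''+6q^2\bigr)+t^4\bigl(qq''-q'^2+2q^3\bigr)=0.
  \]
  Hence $q''=-6q^2$ and $q'^2=-4q^3$.

  The origin is a non-isolated zero of $W\geq0$, so the quadratic form $\frac12|c|^2-2\Re(q(0)c^2)$ is degenerate, that is, $|q(0)|=\frac14$. After a rotation of $\disc$ we have $q(0)=-\frac14$, so $q'(0)=\pm\frac14$. After a further rotation by $\pi$ if necessary, $q'(0)=-\frac14$. The equation $q''=-6q^2$ then gives $q(s)=-(s-2)^{-2}$. As $W$ and its gradient vanish at $0$,
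  \[
    W(c)=\tfrac12\bigl(|c-1|^2-1\bigr)-\log|c-1|.
  \]
  This formula defines a real-analytic function on $\mathbb C\setminus\{1\}$, whose zero set is the circle $S=\{|c-1|=1\}$. Moreover $Q=(z-w)^{-2}-(z+w-2)^{-2}$, which is also the value of the quotient in \eqref{eq:kernel} for the function $(z-1)^2$. Integrating in $z$ with $w$ fixed shows that $f$ is a M\"obius transform of $(z-1)^2$. So there is a biholomorphic map $\xi\colon S^2\to\mathbb C\cup\{\infty\}$ such that $f_m$ agrees on $\disc$ with
  \[
    \Phi(z)=\xi^{-1}\bigl((z-1)^2\bigr),\qquad z\in\mathbb C.
  \]

  For $c\in S$ let $\Omega_c=\{|z-c|<1\}$. Call $c$ \emph{good} if $\Phi$ is an injective local isometry from $\Omega_c$ into $M\setminus\Sigma$, and
  \begin{equation}\label{eq:good}
    F(|z-w|)-G\bigl(\Phi(z),\Phi(w)\bigr)=W\Bigl(\frac{z+w}2\Bigr)\qquad\text{for all distinct }z,w\in\Omega_c.
  \end{equation}
  We have shown that $0$ is good. Let $c$ be good and $c'\in S\cap\Omega_c$. Since $W(c')=0$, equation \eqref{eq:good} shows that $m'=\Phi(c')$ is a centre. After a rotation of $\disc$, the holomorphic maps $f_{m'}$ and $\Phi(c'+\cdot)$ agree near $0$, and hence on all of $\disc$. Both sides of \eqref{eq:good} are then real-analytic on $\Omega_{c'}\times\Omega_{c'}$, by \eqref{eq:utilde} for $m'$, and they agree near $(c',c')$. So $c'$ is good. It follows that every point of $S$ is good.

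  The discs $\Omega_c$ cover $\{0<|z-1|<2\}$, which has area $4\pi$. The map $\Phi$ is therefore a two-to-one local isometry of this set onto $\{0<|\xi|<4\}$, and the latter has area $2\pi=A$. This is impossible, because the open set $\{|\xi|>4\}$ has positive area.
\end{proof}

\begin{lemma}\label{lem:rim}
  There are at least two centres, and $\partial B_m\subset\Sigma$ for every centre $m$.
\end{lemma}

\begin{proof}
  Let $Z_m$ be the set of pairs in \eqref{eq:opposite}. We first show that
  \begin{equation}\label{eq:Z}
    Z=\bigcup_{m\in\cC}Z_m.
  \end{equation}
  The union contains every pair in $Z$ at distance less than $2$, and it is closed in $Z$ by Lemma~\ref{lem:finite}. Near a pair of $Z$ outside the union, $d$ would be constant on $Z$. This contradicts Lemma~\ref{lem:test}(b) for $\chi=-1/d$, since $\cL(-1/t)=-4/t^3<0$.

  Suppose that $\cC=\{m\}$. Choose the pole of $\zeta$ outside $\overline{B_m}$, and let $\chi=d(x,y)^2/16-U(x)-U(y)$. At the pair $(f_m(z),f_m(-z))$, the value of $\chi$ is $-|z|^2/4$ plus a function that is harmonic on $\disc$ and continuous on $\overline\disc$. So $\chi$ attains its minimum over $Z=Z_m$ at a pair with $|z|=1$. Lemma~\ref{lem:test}(b) gives $1-1-1\geq0$, a contradiction.

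  Finally, suppose that $\partial B_m\not\subset\Sigma$. In a flat chart around a point of $\partial B_m\setminus\Sigma$, the map $f_m$ is a Euclidean motion, so $\partial B_m$ is an arc of a unit circle with $B_m$ on its inner side. The same holds for every other $\partial B_{m'}$ through this point. The two circles are different, for otherwise the inner normal geodesic of length $1$ would end at both $m$ and $m'$. Hence the points of $(\partial B_m\cap\partial B_{m'})\setminus\Sigma$ are isolated. As $\cC$ is finite, some point $x_0\in\partial B_m\setminus\Sigma$ lies on no other $\partial B_{m'}$. We may assume that $x_0=f_m(1)$, and we put $y_0=f_m(-1)$. The pair $(x_0,y_0)$ is at distance $2$, so it lies in no other $Z_{m'}$. By \eqref{eq:Z}, the sets $Z$ and $Z_m$ coincide near it.

  Extend $z=f_m^{-1}$ to a flat coordinate around $x_0$, and let
  \[
    \chi(x,y)=\log d(x,y)+\varphi_1(x),\qquad\varphi_1=-\log|z|-\Re z-\tfrac14(\Im z)^2.
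  \]
  On $Z_m$ we have $\chi=\log2-\Re z-\frac14(\Im z)^2$. Since $\Re z\leq1-\frac12(\Im z)^2$ on $\overline\disc$, this has a local minimum at $(x_0,y_0)$. But $\cL(\log t)=0$ and $\Delta\varphi_1=-\frac12$, contrary to Lemma~\ref{lem:test}(b).
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
  Let $m\neq m'$ be centres. By Lemmas~\ref{lem:flat} and~\ref{lem:rim}, each of the connected sets $B_m$, $B_{m'}$ misses the boundary of the other, so they are equal or disjoint. They are not equal, since $m$ is the only point of $B_m$ at distance $1$ from $\partial B_m$. Their areas add up to $A$, so their closures cover $M$, and they are the two sides of the Jordan curve $\Gamma=\partial B_m=\partial B_{m'}$.

  It remains to check that the two discs are glued isometrically. Let $f$ be $f_m$ or $f_{m'}$, and let $0<\delta<1$. We claim that
  \begin{equation}\label{eq:glue}
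    d\bigl(f(z_0),f(z)\bigr)\geq(1-\delta)|z-z_0|
  \end{equation}
  whenever $|z_0|=1$, $|z|\leq1$ and $r=|z-z_0|$ is small enough in terms of $\delta$. The ball $B(f(z_0),r)$ contains, in each of the two flat discs, the points at Euclidean distance less than $r$ from the preimage of $f(z_0)$. These have total area $\pi r^2-O(r^3)$. If \eqref{eq:glue} fails, the ball also contains the image under $f$ of
  \[
    \{w\in\disc:|w-z|<\delta r,\ |w-z_0|>r\},
  \]
  which contributes a further area of at least $c(\delta)r^2$, with $c(\delta)>0$. For small $r$ this contradicts \eqref{eq:bishop}.

  Since $f_m$ and $f_{m'}$ are $1$-Lipschitz, \eqref{eq:glue} shows that both parametrize $\Gamma$ by arc length. They therefore combine to a $1$-Lipschitz homeomorphism $\Psi$ from the doubly covered unit disc onto $M$. A shortest path in $M$ either lies in one of the open flat discs, or passes through a point of $\Gamma$. In the second case, if the path is short enough, we apply \eqref{eq:glue} to that point and each endpoint. In both cases we see that $\Psi^{-1}$ stretches sufficiently small distances by a factor of at most $(1-\delta)^{-1}$. As $M$ is a length space and $\delta$ is arbitrary, $\Psi^{-1}$ is $1$-Lipschitz, and $\Psi$ is an isometry.
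\end{proof}

\section{Relation with earlier estimates}\label{sec:relation}

The bounds of Shioya~\cite{Shioya} and Stehl\'{\i}k~\cite{Stehlik} come from estimating the lengths of the distance circles about a point and then averaging over the point. The argument of Calabi and Cao~\cite{CalabiCao} is closer in spirit to ours. It combines Hersch's inequality $\lambda_1A\leq8\pi$ for the first eigenvalue~\cite{Hersch}, which rests on uniformization, with the inequality $\lambda_1\geq\pi^2/D^2$ of Zhong and Yang~\cite{ZhongYang}, which rests on the curvature bound. Neither inequality is an equality for the doubly covered disc. Our proof uses the same two sources of information within a single function, and on that surface nothing is lost: for $z$ and $w$ in one face of the doubly covered unit disc, $u(z,w)=|z+w|^2/8$, which vanishes on all pairs of opposite points.

Two-point maximum principles are a well-established tool; see the survey~\cite{Brendle}, and the proof of the Zhong--Yang inequality by Andrews and Clutterbuck~\cite{AndrewsClutterbuck}. There, as in Kendall's mirror coupling~\cite{Kendall}, the two points move oppositely along the geodesic joining them and in parallel across it. In Lemma~\ref{lem:smooth} they move oppositely in both directions, so that the two variations span a complex line in the tangent space of $M\times M$. This is what makes the mixed derivatives of $G$ cancel. The estimate \eqref{eq:second} is then an instance of the plurisubharmonicity of minus the logarithm of distance under a lower curvature bound, an idea due to Takeuchi~\cite{Takeuchi} and developed by Greene and Wu~\cite{GreeneWu}. In Section~\ref{sec:equality}, the spreading of the zero set in Lemma~\ref{lem:flat} is in the spirit of Bony's maximum principle~\cite{Bony}, and the final gluing step is a simple case of Lipschitz--volume rigidity~\cite{Li}.

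The topology of the sphere enters through \eqref{eq:U}, and it cannot be dispensed with: the round projective plane has $A/D^2=8/\pi$. We do not improve the bound $5\pi/6$ obtained for projective planes in~\cite{Stehlik}.

\section{Spheres with a lower curvature bound}\label{sec:kappa}

For $\kappa\in\mathbb R$, let $\sn$ be the solution of $\sn''+\kappa\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$. Then $v_\kappa(r)=2\pi\int_0^r\sn(t)\,dt$ is the area of a disc of radius $r$ in the simply connected surface of constant curvature $\kappa$. Shioya~\cite[Theorem~1]{Shioya} estimated the area of a closed surface in terms of its diameter and a lower curvature bound $\kappa$. For spheres, our method gives the optimal estimate.

\begin{proposition}\label{prop:kappa}
  A smooth Riemannian two-sphere with Gaussian curvature $K\geq\kappa$, area $A$ and diameter $D$ satisfies
  \[
    A\leq2v_\kappa(D/2).
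  \]
  This is best possible for every $\kappa$ and every $D>0$, where $D\leq\pi/\sqrt\kappa$ if $\kappa>0$.
\end{proposition}

\begin{proof}
  If $\kappa>0$, then $D\leq\pi/\sqrt\kappa$ by Myers' theorem. So in all cases $\sn>0$ on $(0,R]$ for some $R>D/2$. In the proof of Lemma~\ref{lem:smooth}, replace $1-2s/\ell$ by $J(s)=\sn(\ell/2-s)/\sn(\ell/2)$. Then \eqref{eq:second} becomes
  \[
    \ell_2''(0)\leq\int_0^\ell\bigl(J'^2-\kappa J^2\bigr)\,ds=2\,\frac{\sn'(\ell/2)}{\sn(\ell/2)}.
  \]
  Writing $h(t)=k(t/2)$, we see that the lemma holds with $\cL h(\ell)$ replaced by the value of $(\sn\cdot k')'/\sn$ at $\ell/2$. Fix $0<\varepsilon<1$ and choose $k$ with
  \[
    k'(r)=\frac{1-\varepsilon}{\sn(r)}\Bigl(1-\frac{v_\kappa(r)}{v_\kappa(R)}\Bigr).
  \]
  Then $k'>0$ on $(0,D/2]$, $k(r)=(1-\varepsilon)\log r+O(1)$ as $r\downarrow0$, and $(\sn\cdot k')'/\sn=-2\pi(1-\varepsilon)/v_\kappa(R)$. As in the proof of Theorem~\ref{thm:smooth}, the function $h(d)-G$ attains its minimum off the diagonal, and we obtain $4\pi/A\geq2\pi(1-\varepsilon)/v_\kappa(R)$. Now let $\varepsilon\downarrow0$ and $R\downarrow D/2$.

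  For sharpness, consider $\phi(t)=\sn(\min\{t,D-t\})$, which satisfies $\phi''+\kappa\phi\leq0$ in the sense of distributions. Convolution with a narrow even mollifier multiplies every solution of $y''+\kappa y=0$ by the same constant, which is close to $1$. Convolving $\phi$ and dividing by this constant gives a smooth function $\widetilde\phi$ that equals $\phi$ away from $D/2$ and satisfies $\widetilde\phi''+\kappa\widetilde\phi\leq0$. The metric $dt^2+\widetilde\phi(t)^2d\theta^2$, $0\leq t\leq D$, defines a smooth sphere with $K\geq\kappa$ and diameter $D$. Its area tends to $2v_\kappa(D/2)$ as the mollifier narrows.
\end{proof}

\section*{Use of AI}

The proofs in this paper were found and written by an AI assistant (Claude, Anthropic).

\end{document}
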